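\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks

\def\R{\mathbf R}
\def\cK{\mathcal K}
\def\cB{\mathcal B}
\def\cG{\mathcal G}
\def\cL{\mathcal L}
\let\pa=\partial
\let\na=\nabla
\let\la=\lambda
\let\ep=\epsilon
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Condensation for the Kaniadakis--Quarati equation]
{Bose--Einstein condensation and local behavior for the Kaniadakis--Quarati equation}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For radial data, Hopf proved that solutions of the 3-D Fokker--Planck equation for bosons relax to the Bose--Einstein distribution, which contains a condensate above the critical mass. We remove the symmetry assumption and determine how the condensate appears. Every solution of supercritical mass condenses in finite time, the singularity has a universal isotropic profile, and the solution has a unique continuation, which relaxes exponentially fast. For an open and dense set of blow-up data, the maximum grows like $(T-t)^{-2}$ and the condensate then grows linearly, as predicted by Sopik, Sire and Chavanis.
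\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the 3-D Kaniadakis--Quarati equation
\begin{equation}\label{eq:KQ}
\left\{
\begin{aligned}
&\pa_tf=\Delta f+\dv\big(vf(1+f)\big),\quad t>0,\ v\in\R^3,\\
&f|_{t=0}=f_0\ge0.
\end{aligned}
\right.
\end{equation}
It was introduced in \cite{KQ} and describes the velocity distribution of a homogeneous Bose gas in a heat bath. The mass $m=\int f_0\,dv$ is conserved, and the free energy
\[
H(f)=\int\Big(\frac{|v|^2}2f+\Phi(f)\Big)dv,\qquad \Phi(s)=s\log s-(1+s)\log(1+s),
\]
decreases. The steady states
\[
F_\mu(v)=\frac1{e^{|v|^2/2+\mu}-1},\qquad\mu\ge0,
\]
have mass at most $m_c=\int F_0\,dv<\infty$. Among measures of mass $m$, the free energy is minimized by
\begin{equation}\label{eq:min}
\nu_\infty=\begin{cases}F_\mu\,dv\ \text{ with }\int F_\mu\,dv=m,& m\le m_c,\\
F_0\,dv+(m-m_c)\delta_0,& m>m_c;\end{cases}
\end{equation}
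see \cite{BGT}. The Dirac mass is the Bose--Einstein condensate.

In dimensions one and two there is no critical mass, and we refer to \cite{CRS,CCLR} for the global theory. In dimension three, Sopik, Sire and Chavanis \cite{SSC} studied radial solutions by formal asymptotics. For $m>m_c$ they made {\bf three predictions}: {\it (1) the solution blows up at a finite time $T$, with $\|f(t)\|_{L^\infty}$ of order $(T-t)^{-2}$; (2) after $T$, the mass of the condensate grows linearly; (3) the equilibrium is approached exponentially fast.} Numerical results can be found in \cite{CHW}.

Toscani \cite{T} proved by a virial argument that blow-up occurs if the mass is large enough or the datum is concentrated enough. Carrillo, Hopf and Rodrigo \cite{CHR} obtained condensation, continuation and relaxation for a one-dimensional model with a stronger drift. The work closest to ours is that of Hopf \cite{H}. She constructed global measure solutions
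\[
\nu_t=f(t,v)\,dv+a(t)\delta_0
\]
as limits of truncated problems. For radial data, she showed that $f(t)$ is either bounded or asymptotic to $2/|v|^2$ at the origin, and that $\nu_t\to\nu_\infty$. Her analysis of the profile rests on an ordinary differential equation in $|v|$. Comparison with radial solutions gives only partial information on other data. As far as we know, the following problem has remained open, and its second part has remained open even for radial data.\smallskip

{\it Do condensation and relaxation hold without symmetry? Does the condensate appear according to the laws (1) and (2)?}\smallskip

We answer both questions for bounded data with polynomial decay. Every solution with $m>m_c$ condenses in finite time. For every mass, there is a Lipschitz function $\la(t)\ge0$ such that
\[
f(t,v)=\frac2{|v|^2+\la(t)^2}+O\Big(\frac1{|v|+\la(t)}\Big),\qquad \la(t)a(t)=0.
\]
The measure solution is unique, and it converges to $\nu_\infty$ exponentially fast in total variation. At the blow-up time,
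\[
f(T,v)=\frac2{|v|^2}+\frac{\alpha+o(1)}{|v|}\quad\text{as }v\to0
\]
for some $\alpha\ge0$, and this number determines both laws:
\[
\lim_{t\uparrow T}(T-t)^2\|f(t)\|_{L^\infty}=\frac{2\pi^2}{9\alpha^2},\qquad
\lim_{t\downarrow T}\frac{a(t)}{t-T}=12\pi\alpha.
\]
We show that $\alpha>0$ for an open and dense set of blow-up data. The case $\alpha=0$ also occurs. The blow-up is then faster than $(T-t)^{-2}$, and we do not determine its rate.

Our method has parallels with the work of Shen, Wang and Zhang \cite{SWZ} on boundary layer separation for the steady Prandtl equation (see \cite{DM,DGIM} for precise separation laws). They bound the derivative in the evolution variable by the maximum principle, which turns the equation into a one-sided differential inequality in the transversal variable. They then work at the scale set by the degenerating quantity, where a lower bound on the lifespan yields a bound on the rate. A test function argument shows that the singularity does occur. Here $\la$ takes the place of the wall shear, the mass function takes the place of the von Mises variable, and the maximum principle is used in its $L^1$ form.

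Bounds on the time derivative have also been used in one-dimensional and radial settings in \cite{CHR,H}, and for gradient blow-up in \cite{GH,AtS}. The new point is Lemma \ref{lem:oneside}: since the drift is radial, the bound on $\pa_tf$ also controls the angular oscillation of $f$, and the one-sided inequality survives without symmetry. For genericity we differentiate a monotone function of a parameter almost everywhere, an idea familiar from \cite{St,FRS}.\smallskip

Section 2 contains the construction of solutions and the bound on the time derivative. Condensation in finite time is proved in Section 3. Section 4 gives the profile, a lower bound on the blow-up rate, and uniqueness. The local behavior at the onset of condensation is the subject of Section 5, and relaxation is treated in Section 6.

\section{The truncated equation and the mass function}

We write $r=|v|$ and $h(s)=s(1+s)$. The mean of a function $g$ over the sphere of radius $r$ is $\bar g(r)$, and $\|\cdot\|$ is the total variation norm. The data belong to the class
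\[
\cK=\Big\{f_0\in C(\R^3):\ f_0\ge0,\ f_0\not\equiv0,\ \|f_0\|_{\cK}=\sup\,(1+r)^8|f_0|<\infty\Big\}.
\]
We fix $R\ge1$ with $\|f_0\|_\cK\le R$. Unless stated otherwise, the positive constants $c,C$ depend only on $R$.

\begin{definition}\label{def:sol}
Let $\nu_t=f(t)\,dv+a(t)\delta_0$, $t\ge0$, be nonnegative measures of constant mass. Assume that, in total variation, $\nu_t$ is continuous for $t\ge0$ and locally Lipschitz for $t>0$. We call $\nu_t$ a \emph{measure solution} if
\begin{itemize}
\item[(a)] $f$ is a smooth solution of the equation in \eqref{eq:KQ} for $t>0$, $v\ne0$, and $r^2(1+r)^6f$ is bounded;
\item[(b)] for each $t>0$, either $f(t)$ is bounded and $a(t)=0$, or $r^2f(t,v)\to2$ as $v\to0$.
\end{itemize}
\end{definition}

Condition (b) says that a condensate can exist only when the surrounding gas is saturated. The measures \eqref{eq:min} are stationary measure solutions.

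As in \cite{H}, we truncate the drift. Let $\vartheta$ be smooth and nondecreasing on $[0,\infty)$, with $\vartheta(s)\le s$, $\vartheta(s)=s$ for $s\le1$, and $\vartheta$ constant for $s\ge2$. Put $h_N(s)=s(1+N\vartheta(s/N))$ and consider
\begin{equation}\label{eq:trunc}
\pa_tf_N=\Delta f_N+\dv\big(v\,h_N(f_N)\big),\qquad f_N|_{t=0}=f_0.
\end{equation}
Note that $s\le h_N(s)\le h(s)$ and $sh_N'(s)\ge h_N(s)$. Since $h_N'$ is bounded, the next statement is standard parabolic theory; see \cite{LSU,H}.

\begin{proposition}\label{prop:std}
Problem \eqref{eq:trunc} has a unique global solution such that $(1+r)^8f_N$ is bounded on bounded time intervals. It is smooth and positive for $t>0$. Moreover:
\begin{itemize}
\item[1.] The mass is conserved and the comparison principle holds.
\item[2.] The $L^1$ distance between two solutions is nonincreasing.
\item[3.] Let $\Phi_N''=1/h_N$ with $\Phi_N=\Phi$ on $[0,N]$, and define $H_N$ like $H$, with $\Phi_N$ in place of $\Phi$. Then
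\[
H_N(f_N(t))+\int_0^t\!\!\int\frac{|\na f_N+vh_N(f_N)|^2}{h_N(f_N)}\,dv\,ds\le H_N(f_0).
\]
\end{itemize}
\end{proposition}

We denote by $T=T(f_0)\in(0,\infty]$ the maximal existence time of the bounded solution of \eqref{eq:KQ}. This solution equals $f_N$ as long as it stays below $N$. By comparison with $y'=3h(y)$, there is $t_0=t_0(R)\in(0,\frac14)$ such that it stays below $2R$ on $[0,4t_0]$. We always take $N\ge2R$.

We shall often use the De Giorgi--Nash--Moser estimates \cite{AS,LSU}. Let $z$ be a weak solution of $\pa_tz=\Delta z+\dv(Vz)$ in $B_{2\rho}(v_0)\times(t-4\rho^2,t]$, with $|V|\le A/\rho$. Then, for some $\gamma=\gamma(A)>0$,
\begin{equation}\label{eq:local}
\|z(t)\|_{L^\infty(B_\rho(v_0))}+\rho^\gamma[z(t)]_{C^\gamma(B_\rho(v_0))}\le \frac{C(A)}{\rho^{3}}\sup_{t-4\rho^2<s\le t}\|z(s)\|_{L^1(B_{2\rho}(v_0))}.
\end{equation}
Nonnegative solutions also satisfy the Harnack inequality.

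\begin{lemma}\label{lem:ft}
We have $f_N\le Cr^{-3}(1+r)^{-5}$ for $t\ge0$, and
\begin{equation}\label{eq:ft}
\|\pa_tf_N(t)\|_{L^1}\le C\quad\text{for }t\ge t_0.
\end{equation}
\end{lemma}

\begin{proof}
Let $g\ge f_N$ be the solution of \eqref{eq:trunc} with datum $R(1+r^2)^{-4}$. It is radial. The function $\zeta=\pa_1g$ vanishes on $\{v_1=0\}$ and solves
\[
\pa_t\zeta=\Delta\zeta+h_N'(g)\,v\cdot\na\zeta+\big(4h_N'(g)+h_N''(g)\,v\cdot\na g\big)\zeta.
\]
By the maximum principle in $\{v_1>0\}$, $g$ is nonincreasing in $r$. Conservation of mass then gives $f_N\le g\le Cr^{-3}$. For $r\ge4$ and any $K>0$,
\[
\Delta(Kr^{-8})+\dv\big(vh_N(Kr^{-8})\big)\le K(56r^{-10}-5r^{-8})\le0.
\]
Comparison in $\{r>4\}$ proves the first bound.

On $[0,4t_0]$, the function $f_N$ does not depend on $N$ and is at most $C(1+r)^{-8}$. Interior Schauder estimates in cylinders of radius $c/(1+r)$ give
\begin{equation}\label{eq:tail}
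|\na f_N|\le C(1+r)^{-7},\qquad|\pa_tf_N|\le C(1+r)^{-6}
\end{equation}
for $t_0\le t\le4t_0$. To get \eqref{eq:ft}, apply the $L^1$ contraction to $f_N(t+\ep)$ and $f_N(t)$, divide by $\ep$, and let $\ep\to0$.
\end{proof}

In this proof, $t_0$ may be replaced by any smaller positive time if the constants are allowed to depend on it. For large $r$, the bounds \eqref{eq:tail} also hold, locally uniformly in $t>0$, for $f_N$ and for every function satisfying (a). This justifies the integrations by parts at infinity below.

By Lemma \ref{lem:ft}, a subsequence of $f_N$ converges, with all derivatives and locally uniformly in $\{t>0,\ v\ne0\}$, to a solution $f$ of the equation in \eqref{eq:KQ}. We set
\begin{equation}\label{eq:nu}
a(t)=m-\int f(t)\,dv\ge0,\qquad\nu_t=f(t)\,dv+a(t)\delta_0.
\end{equation}
Then $f_N(t)\,dv\rightharpoonup\nu_t$. On $[0,T)$, $f$ is the bounded solution and $a=0$. By \eqref{eq:ft},
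\begin{equation}\label{eq:Lip}
\|\nu_t-\nu_s\|\le C|t-s|,\qquad\|\pa_tf(t)\|_{L^1}\le C\qquad(s,t\ge t_0).
\end{equation}
The mass function $\nu_t(B_r)=m-\int_{|v|>r}f\,dv$ satisfies
\begin{equation}\label{eq:mass}
\pa_t\,\nu_t(B_r)=4\pi r^2\big(\pa_r\bar f+r\,\overline{h(f)}\big).
\end{equation}
The same identity holds for $f_N$ with $h_N$. Hence
\begin{equation}\label{eq:flux}
\big|\pa_r\bar f+r\,\overline{h(f)}\big|+\big|\pa_r\bar f_N+r\,\overline{h_N(f_N)}\big|\le Cr^{-2}\qquad(t\ge t_0).
\end{equation}

We shall prove in Section 4 that \eqref{eq:nu} is a measure solution, and that it is the only one with datum $f_0$. Property (a) is easy.

\begin{lemma}\label{lem:upper}
We have $f\le Cr^{-2}(1+r)^{-6}$ for $t\ge0$.
\end{lemma}

\begin{proof}
For $0<\rho<r<1$, put $\sigma=r^2-\rho^2$. Then
\[
\Delta\frac1\sigma\le\frac{8r^2}{\sigma^3},\qquad\dv\frac v\sigma\le\frac{3r^2}{\sigma^3},\qquad\dv\frac v{\sigma^2}\le-\frac{r^2}{\sigma^3}.
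\]
Thus $K/\sigma$ is a supersolution for $K\ge11$. It is infinite at $r=\rho$, and for large $K=K(R)$ it exceeds $f$ at $r=1$ and at $t=0$. So $f\le K/\sigma$, and we let $\rho\to0$. For $r\ge1$ we use Lemma \ref{lem:ft}.
\end{proof}

\begin{lemma}\label{lem:kato}
Let $f,g\ge0$ satisfy {\rm(a)}, with $\pa_tf,\pa_tg$ locally bounded in $L^1$ for $t>0$. Put $D=f-g$ and $\beta=1+f+g$. Let $\psi\ge0$ be smooth, with $|\na^j\psi|=O(r^{2-j})$ on $\R^3$ for $j=0,1,2$. Then $\int D_+\psi\,dv$ is locally Lipschitz in $t>0$, and for almost every $t$,
\[
\frac d{dt}\int D_+\psi\,dv=\int_{D>0}\psi\,\pa_tD\,dv\le\int D_+\big(\Delta\psi-\beta\,v\cdot\na\psi\big)dv.
\]
The inequality holds for every $t>0$, and the equality also holds for $\psi=1$.
\end{lemma}

\begin{proof}
The equality follows from the local boundedness of $(1+r^2)\pa_tD$ in $L^1$. We have $\pa_tD=\Delta D+\dv(v\beta D)$, so Kato's inequality gives
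\[
1_{D>0}\,\pa_tD\le\Delta D_++\dv(v\beta D_+)\quad\text{in }\R^3\setminus\{0\}.
\]
Test it with $\psi$, cut off at $r\sim\delta$ and at $r\sim1/\delta$. Since $\beta r^2=O(1+r^2)$, the errors are bounded by a multiple of the integral of $(1+r^2)D_+$ over these two annuli. They vanish as $\delta\to0$.
\end{proof}

\section{Condensation in finite time}

We first show that every solution of supercritical mass develops a condensate.

\begin{theorem}\label{thm:cond}
Let $f_0\in\cK$ have mass $m>m_c$, and put
\[
T_1=4\log\Big(1+\frac1{4(m-m_c)}\int|v|^2(f_0-F_0)_+\,dv\Big).
\]
Then $a(t)>0$ for some $t\le T_1$. In particular, $T\le T_1$.
\end{theorem}

\begin{remark}
The logarithmic dependence on $m-m_c$ agrees with the collapse time predicted in \cite{SSC}.
\end{remark}

\begin{proof}
Apply Lemma \ref{lem:kato} with $g=F_0$ and $\psi=r^2$. Since $x\coth x\ge\max(1,x)$, on the set $\{f>F_0\}$ we have
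\[
\beta r^2\ge(1+2F_0)r^2=r^2\coth\frac{r^2}4\ge\max(4,r^2)\ge\frac72+\frac{r^2}8.
\]
There, $\Delta\psi-\beta v\cdot\na\psi=6-2\beta r^2\le-1-r^2/4$. Thus, for any mass, the function $X(t)=\int r^2(f-F_0)_+\,dv$ satisfies
\begin{equation}\label{eq:X}
X'\le-\int(f-F_0)_+\,dv-\frac14X.
\end{equation}
Suppose that $a=0$ on $[0,T_1]$. Then $\int(f-F_0)_+\,dv\ge m-m_c>0$ on this interval. In particular $X(T_1)>0$. But \eqref{eq:X} gives
\[
X(T_1)+4(m-m_c)\le\big(X(0)+4(m-m_c)\big)e^{-T_1/4}=4(m-m_c),
\]
which is a contradiction.
\end{proof}

\section{The universal profile and the blow-up rate}

We measure the width of the peak of $f$ by
\[
\la(t)=\Big(\frac2{2+\|f(t)\|_{L^\infty}}\Big)^{\frac12}\in[0,1],
\]
with $\la(t)=0$ when $f(t)$ is unbounded. We also write $P_\ell=2/(r^2+\ell^2)$.

\begin{theorem}\label{thm:profile}
Let $f_0\in\cK$ and let $\nu_t$ be given by \eqref{eq:nu}. For all $t\ge0$ and $v\neq0$,
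\begin{equation}\label{eq:profile}
\big|f(t,v)-P_{\la(t)}(v)\big|\le\frac C{|v|+\la(t)},\qquad\la(t)a(t)=0.
\end{equation}
Moreover, $|\la(t)-\la(s)|\le C|t-s|$ for $s,t\ge t_0$. In particular, $\nu_t$ is a measure solution. If $T<\infty$, then $T$ is the first zero of $\la$, and
\[
\|f(t)\|_{L^\infty}\ge c(T-t)^{-2}\quad\text{for }t<T\text{ close to }T.
\]
\end{theorem}

The plan is to reduce the equation at a fixed time to a Riccati equation for $\bar f$. Its solution defines a length $\ell$. We then show that $f$ stays regular for a time of order $\ell$, and that $\ell$ is close to $\la$.

\subsection{One-sided estimate on the spherical mean}

Let $d\theta$ be the uniform probability measure on $S^2$. We measure the angular oscillation of a function $g$ by
\[
\omega[g](r)=\iint|g(r\theta)-g(r\theta')|\,d\theta\,d\theta'.
\]
Note that $\overline{|g-\bar g|}\le\omega[g]$.

\begin{lemma}\label{lem:oneside}
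For $t\ge t_0$,
\begin{equation}\label{eq:osc}
\int_0^\infty\omega[f(t)]\,dr\le C.
\end{equation}
Furthermore, there are $C_0=C_0(R)\ge1$ and functions $e_N(t,r)\ge0$ such that
\begin{equation}\label{eq:oneside}
\pa_r\bar f_N+r\,h(\bar f_N)\ge-e_N,\qquad\int_\rho^\infty e_N\,dr\le\frac{C_0}\rho\quad\text{for all }\rho>0.
\end{equation}
\end{lemma}

\begin{proof}
Fix a unit vector $n$, and let $v^*=v-2(v\cdot n)n$ and $\Pi=\{v\cdot n>0\}$. Put
\[
D=f_N(t,v)-f_N(t,v^*),\qquad J=h_N(f_N(t,v))-h_N(f_N(t,v^*)).
\]
Then $\pa_tD=\Delta D+\dv(vJ)$, and $J$ is the product of $D$ and a smooth positive function. By Kato's inequality,
\[
\Delta|D|+\dv(v|J|)\ge-|\pa_tD|.
\]
We test this in $\Pi$ with $\psi=(v\cdot n)(r^2+\rho^2)^{-1/2}$, where $\rho>0$. In $\Pi$ we have $0\le\psi\le1$ and
\[
-\Delta\psi=(v\cdot n)\frac{2r^2+5\rho^2}{(r^2+\rho^2)^{5/2}},\qquad v\cdot\na\psi=(v\cdot n)\frac{\rho^2}{(r^2+\rho^2)^{3/2}}.
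\]
Both $\psi$ and $D$ vanish on $\pa\Pi$, so there are no boundary terms. By \eqref{eq:ft},
\begin{equation}\label{eq:reflect}
\int_\Pi(v\cdot n)\frac{|D|+\rho^2|J|}{(r^2+\rho^2)^{3/2}}\,dv\le\int_\Pi|\pa_tD|\,dv\le C.
\end{equation}

Now average over $n$. Fix $\theta\in S^2$, and write $\theta\cdot n=\cos\phi$ with $0\le\phi\le\pi/2$. The reflected vector $\theta^*$ makes the angle $2\phi$ with $-\theta$, and $\cos\phi\sin\phi\,d\phi=\frac14\sin(2\phi)\,d(2\phi)$. So the map $n\mapsto\theta^*$ sends $(\theta\cdot n)_+\,dn$ to one quarter of the uniform measure. Therefore \eqref{eq:reflect} yields
\begin{equation}\label{eq:avg}
\int_0^\infty\frac{r^3}{(r^2+\rho^2)^{3/2}}\Big(\omega[f_N]+\rho^2\,\omega[h_N(f_N)]\Big)dr\le C.
\end{equation}
Letting $\rho\to0$ and then $N\to\infty$, we get \eqref{eq:osc} from Fatou's lemma. We also read from \eqref{eq:avg} that $\int_\rho^{2\rho}r\,\omega[h_N(f_N)]\,dr\le C/\rho$. A dyadic sum gives
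\[
\int_\rho^\infty r\,\omega[h_N(f_N)]\,dr\le\frac C\rho.
\]

Finally, for $s,s'\ge0$ we have $h_N(\min(s,s'))\le s+ss'$, and hence
\[
\tfrac12\big(h_N(s)+h_N(s')\big)\le s+ss'+\tfrac12|h_N(s)-h_N(s')|.
\]
Take $s=f_N(r\theta)$ and $s'=f_N(r\theta')$, and integrate in $\theta,\theta'$. This gives
\[
\overline{h_N(f_N)}\le h(\bar f_N)+\tfrac12\omega[h_N(f_N)].
\]
In view of \eqref{eq:flux}, we obtain \eqref{eq:oneside} with $e_N=Cr^{-2}+\frac r2\omega[h_N(f_N)]$.
\end{proof}

Since \eqref{eq:oneside} is uniform in $N$, it rules out a condensate inside an unsaturated gas.

\begin{corollary}\label{cor:sat}
If $t\ge t_0$ and $\liminf_{r\to0}r^2\bar f(t,r)=0$, then $a(t)=0$.
\end{corollary}

\begin{proof}
Choose $\rho\le1/(24C_0)$ with $\bar f(t,\rho)<1/(16\rho^2)$, and put
\[
\Lambda(r)=\frac1{16\rho^2}+\frac{C_0}r\ge1,\qquad0<r\le\rho.
\]
For large $N$, \eqref{eq:oneside} gives
\[
\bar f_N(r)\le\Lambda(r)+\int_r^\rho s\,h(\bar f_N(s))\,ds.
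\]
If $\bar f_N\le2\Lambda$ on $[r,\rho]$, the integral is at most
\[
6\int_r^\rho s\Lambda(s)^2\,ds\le\frac1{32\rho^2}+12C_0^2\log\frac\rho r\le\frac12\Lambda(r).
\]
By continuity, $\bar f_N\le2\Lambda$ on $(0,\rho]$. Thus $\int_{B_r}f_N\,dv\to0$ as $r\to0$, uniformly for large $N$, and so $a(t)=0$.
\end{proof}

\begin{lemma}\label{lem:riccati}
For each $t\ge2t_0$ there is $\ell(t)\in[0,1]$ such that
\begin{equation}\label{eq:rough}
|f(t,v)-P_{\ell(t)}(v)|\le C/r\quad\text{for all }v\ne0.
\end{equation}
Moreover, $f(t,v)-\bar f(t,r)=o(1/r)$ as $v\to0$.
\end{lemma}

\begin{proof}
Let $Q$ be a rotation and $D=f(t,v)-f(t,Qv)$. Then $\pa_tD=\Delta D+\dv(VD)$, with $|V|\le C/r$ for $r\le1$ by Lemma \ref{lem:upper}. At each time,
\[
\int_{\rho/2<|v|<2\rho}|D|\,dv\le C\rho^2\int_{\rho/2}^{2\rho}\omega[f]\,dr.
\]
By \eqref{eq:osc} and \eqref{eq:local}, the functions $\rho D(t,\rho\,\cdot)$, $\rho\le c$, are bounded by $C$ in $C^\gamma$ near the unit sphere. For fixed $t$, their $L^1$ norms there tend to zero with $\rho$, uniformly in $Q$. Hence they tend to zero uniformly. Averaging over $Q$, we get $|f-\bar f|\le C/r$ for $r\le1$, and also the last assertion.

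It follows that $\overline{f^2}=\bar f^2+O(r^{-2})$. Regard $y=\bar f(t,\cdot)$ as a function of $\sigma=r^2/2$. By \eqref{eq:flux} and Lemma \ref{lem:upper},
\[
y'+y^2=q(\sigma),\qquad|q(\sigma)|\le C\sigma^{-3/2},\qquad0<\sigma\le\tfrac12.
\]
So $Y=\exp\int y\,d\sigma$ is a positive nondecreasing solution of $Y''=qY$. For small $\sigma_0=\sigma_0(R)$, the equations
\[
Y_0=1-\int_0^{\sigma_0}\min(s,\sigma)\,q(s)Y_0(s)\,ds,\qquad Y_1=\sigma+\int_0^\sigma(\sigma-s)\,q(s)Y_1(s)\,ds
\]
can be solved on $(0,\sigma_0]$ by contraction, in the norms $\sup|Y_0|$ and $\sup|Y_1|/\sigma$. They give a fundamental system with $Y_0'(\sigma_0)=0$ and
\[
Y_0=1+O(r),\quad Y_0'=O(1/r),\qquad Y_1=\sigma(1+O(r)),\quad Y_1'=1+O(r).
\]
We take $\sigma_0$ so small that the terms $O(r)$ are at most $\frac12$ in absolute value. Write $Y=c_0Y_0+c_1Y_1$. Then $c_0=Y(0+)\ge0$ and $c_1=Y'(\sigma_0)/Y_1'(\sigma_0)\ge0$. Therefore
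\[
y=\frac{Y'}Y=\frac{c_1(1+O(r))+c_0\,O(1/r)}{(c_0+c_1\sigma)(1+O(r))}=\frac{c_1}{c_0+c_1\sigma}+O(1/r).
\]
This proves \eqref{eq:rough} for $\sigma\le\sigma_0$, with $\ell^2=\min(1,2c_0/c_1)$. For $\sigma\ge\sigma_0$, it follows from Lemma \ref{lem:upper}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:profile}}

For times up to $4t_0$ we have $\la\ge c$, and the assertions follow from Lemma \ref{lem:ft} and \eqref{eq:tail}. Let $t\ge3t_0$ and $\ell=\ell(t)$. If $\ell=0$, then $\la(t)=0$ and \eqref{eq:profile} is just \eqref{eq:rough}. We therefore assume $\ell>0$.\smallskip

\noindent{\bf Step 1. The lifespan at scale $\ell$.} Let $g$ be any function with $|g-P_{\ell'}|\le C/r$. We claim that, for small $\ep=\ep(R)$,
\begin{equation}\label{eq:gap}
\ell'\le\ep\ell\quad\Longrightarrow\quad\|g-f(t)\|_{L^1}\ge\ep\ell.
\end{equation}
Indeed, let $\rho=\ep\ell$. Then $P_{\ell'}\ge\rho^{-2}$ in $B_\rho$, so
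\[
\int_{B_\rho}g\,dv\ge\frac{4\pi}3\rho-C\rho^2,\qquad\int_{B_\rho}f(t)\,dv\le C\frac{\rho^3}{\ell^2}+C\rho^2\le C\ep\rho.
\]
This proves \eqref{eq:gap}. Together with \eqref{eq:Lip}, it gives
\begin{equation}\label{eq:life}
\ell(s)\ge\ep\ell\quad\text{for }s\in I=(t-c\ell,t+c\ell).
\end{equation}
By Corollary \ref{cor:sat}, $a=0$ on $I$. By \eqref{eq:rough}, $r(1+2f)\le C/\ell$ on $I\times B_3$.\smallskip

\noindent{\bf Step 2. Regularity on $I$.} The equation holds across the origin in the sense of distributions on $I$. For test functions vanishing at $v=0$, this follows by a cut-off, since $f=O(1/r)$. For test functions constant near $v=0$, it follows from $\int f\,dv=m$. Every test function is a sum of two such functions.

Since $vh(f)\in L^\infty(I;L^2_{loc})$, regularity for the heat equation gives $f\in L^2_{loc}(I;H^1_{loc})$. So $f$ is a weak solution of a linear equation with locally bounded drift. It is therefore locally bounded, and then smooth.

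The function $z=\pa_tf$ solves $\pa_tz=\Delta z+\dv(v(1+2f)z)$. Apply \eqref{eq:local} with $\rho=c\ell$ at the points of $B_2$, and use \eqref{eq:Lip}. Outside $B_2$, use the interior estimates \eqref{eq:tail}. We obtain
\begin{equation}\label{eq:ftinf}
\|\pa_tf(t)\|_{L^\infty}\le C\ell^{-3}.
\end{equation}

\noindent{\bf Step 3. Comparison of $\ell$ and $\la$.} Since $\na P_\ell+vP_\ell^2=0$, the difference $E=f(t)-P_\ell$ satisfies
\[
\Delta E+\dv\big(v(f+P_\ell)E\big)=\pa_tf-\dv(vf).
\]
The drift is bounded by $C/\ell$ in $B_{2\ell}$. The local elliptic estimate, \eqref{eq:rough} and \eqref{eq:ftinf} give
\[
\|E\|_{L^\infty(B_\ell)}\le C\Big(\ell^{-3}\|E\|_{L^1(B_{2\ell})}+\ell^2\|\pa_tf\|_{L^\infty}+\ell\|vf\|_{L^\infty(B_{2\ell})}\Big)\le\frac C\ell.
\]
Hence $|E|\le C/(r+\ell)$ in $\R^3$, and so $\la^{-2}=\ell^{-2}+O(\ell^{-1})$. As $\la,\ell\le1$, this implies $c\ell\le\la\le C\ell$ and $|\la-\ell|\le C\ell^2$. Consequently $|P_\la-P_\ell|\le C\ell^3(r+\ell)^{-4}$, and \eqref{eq:profile} follows.

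By \eqref{eq:life}, the set $\{\la>0\}$ is open, and $\la(t)\le C|t-s|$ whenever $\la(s)=0$. On $\{\la>0\}$, \eqref{eq:ftinf} gives $|(\la^{-2})'|\le C\la^{-3}$, that is, $|\la'|\le C$. Thus $\la$ is Lipschitz. The remaining assertions follow at once. \qed

\subsection{Uniqueness}

\begin{proposition}\label{prop:unique}
If $\nu_t$ and $\tilde\nu_t$ are measure solutions, then $\|(\nu_t-\tilde\nu_t)_+\|$ is nonincreasing. In particular, each $f_0\in\cK$ gives exactly one measure solution, the order of the data is preserved, and $\|\nu_t-\tilde\nu_t\|\le\|\nu_0-\tilde\nu_0\|$.
\end{proposition}

\begin{proof}
Let $D=f-\tilde f$ and $d_\pm=\int D_\pm\,dv+(a-\tilde a)_\pm$. These functions are locally Lipschitz for $t>0$, and $d_+-d_-$ is constant. So it suffices to show that, at almost every time, one of $d_+'$ and $d_-'$ is nonpositive. After exchanging the two solutions if necessary, we are in one of two cases:
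\begin{itemize}
\item[(i)] $f(t)$ is bounded and $a(t)=0$;
\item[(ii)] both $r^2f(t)$ and $r^2\tilde f(t)$ tend to $2$ at the origin, and $a(t)\le\tilde a(t)$.
\end{itemize}
In both cases $(a-\tilde a)_+$ vanishes at $t$, and so does its derivative when it exists. It remains to prove $\int_{D>0}\pa_tD\,dv\le0$.

We use Lemma \ref{lem:kato} with $\psi=r^2/(r^2+\ep^2)$, for which
\[
\Delta\psi-\beta v\cdot\na\psi\le(3-\beta r^2)\frac{2\ep^2}{(r^2+\ep^2)^2}.
\]
In case (i), $D_+$ is bounded, so $\int_{D>0}\psi\,\pa_tD\,dv\le O(\ep)$. In case (ii), $\beta r^2\to4$ at the origin, so this integral is at most $O(\ep^2)$. Letting $\ep\to0$ completes the proof.
\end{proof}

\section{Local behavior near the onset of condensation}

We now prove predictions (1) and (2). The peak $P_\la$ has mass deficit $\int(P_0-P_\la)\,dv=4\pi^2\la$. It is therefore natural to combine the condensate and the width of the peak into one function,
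\[
b(t)=a(t)-4\pi^2\la(t).
\]
By \eqref{eq:profile}, $a=b_+$ and $4\pi^2\la=b_-$.

\begin{theorem}\label{thm:local}
Let $f_0\in\cK$ and $\la(t_*)=0$. There is a number $\alpha(t_*)$ such that
\begin{equation}\label{eq:alpha}
f(t_*,v)=\frac2{|v|^2}+\frac{\alpha(t_*)+o(1)}{|v|}\quad\text{as }v\to0.
\end{equation}
The function $b$ is differentiable at $t_*$, and $b'(t_*)=12\pi\alpha(t_*)$. In particular, if $T<\infty$, then $\alpha=\alpha(T)\ge0$ and
\[
\lim_{t\uparrow T}(T-t)^2\|f(t)\|_{L^\infty}=\frac{2\pi^2}{9\alpha^2}\in(0,\infty],\qquad\lim_{t\downarrow T}\frac{a(t)}{t-T}=12\pi\alpha.
\]
\end{theorem}

\begin{theorem}\label{thm:generic}
Let $\cB=\{f_0\in\cK:T<\infty\}$ and $\cG=\{f_0\in\cB:\alpha(T)>0\}$. Then $\cG$ is open in $\cK$ and dense in $\cB$, for the norm $\|\cdot\|_\cK$. Moreover, for every $f_0\in\cK$, the set of $\kappa>0$ with $\kappa f_0\in\cB\setminus\cG$ has Lebesgue measure zero.
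\end{theorem}

\subsection{Proof of Theorem \ref{thm:local}}

Put $M(t,r)=\nu_t(B_r)-8\pi r$ and $D=f-2/r^2$, so that $\pa_rM=4\pi r^2\bar D$. In terms of $M$, identity \eqref{eq:mass} reads
\[
\pa_tM=\pa_r^2M+\frac2r\pa_rM+G,\qquad G=4\pi r^3\big(\overline{D^2}+\bar f\big).
\]
We regard $M$ and $G$ as radial functions on $\R^3$. By \eqref{eq:Lip} and Lemma \ref{lem:upper}, $M$ is Lipschitz for $t\ge t_0$. So $\pa_tM=\Delta M+G$ holds in the sense of distributions in the whole space. Theorem \ref{thm:profile} gives
\begin{equation}\label{eq:G}
0\le G\le Cr+CG_\la,\qquad G_\la=\frac{\la^4}{r(r^2+\la^2)^2},\qquad\int G_\la\,dv=2\pi\la^2,
\end{equation}
and $M=a-8\pi\la\arctan(r/\la)+O(r^2)$. Since $\la(t)\le C|t-t_*|$, we get for $t\ge t_0$
\begin{equation}\label{eq:M}
|M-a(t_*)|\le C\big(r^2+|t-t_*|\big),\qquad|M-b(t)|\le C\Big(r^2+\frac{|t-t_*|^2}r\Big).
\end{equation}

Let $\Gamma_\tau$ be the heat kernel of $\R^3$, and define
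\[
k(\tau)=\int M(t_*-\tau,v)\,\Delta\Gamma_\tau(v)\,dv,\qquad0<\tau\le t_0.
\]
By \eqref{eq:G},
\[
|k'(\tau)|=\Big|\int G(t_*-\tau)\,\Delta\Gamma_\tau\,dv\Big|\le C\tau^{-\frac12}+C\la(t_*-\tau)^2\tau^{-\frac52}\le C\tau^{-\frac12}.
\]
Thus $k(0+)$ exists. We define $\alpha(t_*)=k(0+)/(12\pi)$, so that
\begin{equation}\label{eq:k}
|k(\tau)-12\pi\alpha(t_*)|\le C\sqrt\tau.
\end{equation}

Next consider the rescaled functions
\[
M_\rho(s,v)=\rho^{-2}\big(M(t_*+\rho^2s,\rho v)-a(t_*)\big).
\]
By \eqref{eq:M}, $|M_\rho|\le C(r^2+|s|)$. By \eqref{eq:G} and the bound $\la\le C\rho^2|s|$, the source $(\pa_s-\Delta)M_\rho$ tends to zero as $\rho\to0$, both in $L^1_{loc}(\R\times\R^3)$ and locally uniformly in $\{v\ne0\}$. So any sequence $\rho\to0$ has a subsequence along which $M_\rho$ and $\na M_\rho$ converge locally uniformly in $\{v\ne0\}$. The limit is a radial solution of the heat equation in $\R\times\R^3$, bounded by $C(r^2+|s|)$. By the Liouville theorem, it is a multiple of $r^2+6s$. The identity $\int M_\rho(-1)\Delta\Gamma_1\,dv=k(\rho^2)$ determines the multiple. Hence the whole family converges:
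\[
M_\rho\to2\pi\alpha(t_*)(r^2+6s).
\]

In particular, $4\pi\rho\bar D(t_*,\rho)=\pa_rM_\rho(0,1)\to4\pi\alpha(t_*)$. Together with the last assertion of Lemma \ref{lem:riccati}, this proves \eqref{eq:alpha}. Also, by \eqref{eq:M},
\[
\rho^{-2}\big(b(t_*\pm\rho^2)-b(t_*)\big)=M_\rho(\pm1,r)+O(r^2+\rho^2/r).
\]
Letting $\rho\to0$ and then $r\to0$, we find $b'(t_*)=12\pi\alpha(t_*)$.

Finally, $b<0$ on $[0,T)$ and $b(T)=0$. So $\alpha\ge0$, and $\la(t)=(3\alpha/\pi+o(1))(T-t)$ as $t\uparrow T$. The two limits follow from $\|f\|_{L^\infty}=2\la^{-2}-2$ and $a=b_+$. \qed

\subsection{Proof of Theorem \ref{thm:generic}}

We need two lemmas. The first says that $\alpha$ depends continuously on the solution.

\begin{lemma}\label{lem:cont}
Let $f_0,\tilde f_0\in\cK$ have norm at most $R$, and let $\la(t_*)=\tilde\la(\tilde t_*)=0$. Then
\[
|\alpha(t_*)-\tilde\alpha(\tilde t_*)|\le Cd^{\frac13},\qquad d=\|f_0-\tilde f_0\|_{L^1}+|t_*-\tilde t_*|.
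\]
\end{lemma}

\begin{proof}
Both numbers are bounded by $C$, by \eqref{eq:profile}, so we may assume $d^{2/3}\le t_0$. Proposition \ref{prop:unique} and \eqref{eq:Lip} give $|k(\tau)-\tilde k(\tau)|\le Cd/\tau$. Now use \eqref{eq:k} with $\tau=d^{2/3}$.
\end{proof}

The second says that a fixed fraction of any added mass reaches the condensate by time $T$.

\begin{lemma}\label{lem:gain}
Let $f_0\in\cB$ and $T=T(f_0)$. For $0<\delta\le1$, let $\nu_t^\delta=f^\delta dv+a^\delta\delta_0$ be the solution with datum $(1+\delta)f_0$. Then $a^\delta(T)\ge c_*\delta$, where $c_*>0$ depends on $f_0$ but not on $\delta$.
\end{lemma}

\begin{proof}
Let $z=f^\delta-f$ and $Z(t,r)=\nu^\delta_t(B_r)-\nu_t(B_r)$. By Proposition \ref{prop:unique}, $z\ge0$ and $Z\ge0$. By Theorem \ref{thm:profile}, we can choose $A\ge1$ large and then $r_1>0$ small so that $r^2f\ge\frac74$ in the triangle
\[
\mathcal T=\big\{(t,r):\ t<T,\ A(T-t)<r<r_1\big\}.
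\]
We also require $r_1\le AT/2$ and $14r_1^{1/4}\le A^{-1/4}$. In $\mathcal T$ we have $h(f^\delta)-h(f)\ge2fz\ge\frac72r^{-2}z$. Since $\pa_rZ=4\pi r^2\bar z$, identity \eqref{eq:mass} gives
\[
\cL Z\ge0\quad\text{in }\mathcal T,\qquad\cL=\pa_t-\pa_r^2-\frac3{2r}\pa_r.
\]

The function $z/\delta\ge0$ has initial value $f_0$. It solves a linear equation whose drift is locally bounded in $\{v\ne0\}$, uniformly in $\delta$. By the Harnack inequality, it has a positive lower bound, independent of $\delta$, for $r_1/2\le r\le r_1$ and $T/2\le t\le T$. So there is $c_1>0$ with $Z(t,r_1)\ge c_1\delta$ for these times.

Let $\xi=r^2/(T-t+r^2)\in(0,1]$ and $\Theta=(r/\xi)^{1/4}$. A computation gives
\[
\cL\Theta=\frac\Theta{r^2}\Big(\frac1{16}-\frac54\xi+\frac34\xi^2\Big)\ge-\frac54r^{-\frac74},\qquad\cL r^{\frac14}=-\frac3{16}r^{-\frac74}.
\]
Hence $W=\frac12A^{-1/4}-\Theta+7r^{1/4}$ satisfies $\cL W\le0$ and $W\le1$ in $\mathcal T$. On the side $r=A(T-t)$ we have $\Theta\ge A^{-1/4}$, so $W\le0$ there. The maximum principle gives $Z\ge c_1\delta W$ in $\mathcal T$. Letting $t\to T$, we obtain
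\[
Z(T,r)\ge\tfrac12c_1A^{-\frac14}\delta\quad\text{for }0<r<r_1.
\]
Since $a(T)=0$, we have $Z(T,0+)=a^\delta(T)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Let $f_0\in\cG$ and let $\eta>0$ be small. Then $a(T+\eta)>0$ by Theorem \ref{thm:local}, and $\la$ has a positive lower bound on $[0,T-\eta]$. Let $\tilde f_0$ be close enough to $f_0$. Proposition \ref{prop:unique} gives $\tilde a(T+\eta)>0$. Combined with \eqref{eq:gap}, it also gives $\tilde\la>0$ on $[0,T-\eta]$. Hence $|\tilde T-T|\le\eta$, and $\tilde\alpha(\tilde T)>0$ by Lemma \ref{lem:cont}. Thus $\cG$ is open.

Now let $f_0\in\cK$. The function $\kappa\mapsto T(\kappa f_0)$ is nonincreasing, so it has a finite derivative at almost every point where it is finite. We show that $\kappa f_0\in\cG$ at each such point. After renaming the datum, we may take $\kappa=1$. In the notation of Lemma \ref{lem:gain}, there is $K$ such that
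\[
T-K\delta\le T^\delta\le T\quad\text{for small }\delta>0.
\]
Suppose that $\alpha(T)=0$. If $t\in[T^\delta,T]$ and $a^\delta(t)>0$, then $\la^\delta(t)=0$ and $b^\delta=a^\delta$ near $t$. Theorem \ref{thm:local} and Lemma \ref{lem:cont} give
\[
(a^\delta)'(t)=12\pi\alpha^\delta(t)=O(\delta^{1/3}),
\]
uniformly in such $t$. Since $a^\delta$ is Lipschitz and $a^\delta(T^\delta)=0$, we get $a^\delta(T)=O(\delta^{4/3})$. This contradicts Lemma \ref{lem:gain}.

Finally, if $f_0\in\cB$, then $\kappa f_0\in\cB$ for all $\kappa\ge1$. So $\kappa f_0\in\cG$ for almost every $\kappa>1$, and $\cG$ is dense in $\cB$.
\end{proof}

\section{Relaxation to equilibrium}

It remains to prove prediction (3). It holds for every mass.

\begin{theorem}\label{thm:relax}
Let $f_0\in\cK$, and let $\nu_\infty$ be given by \eqref{eq:min}. There are $c_*,C_*>0$ such that
\[
\|\nu_t-\nu_\infty\|\le C_*e^{-c_*t}\quad\text{for }t\ge0.
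\]
If $m\ge m_c$, these constants depend only on $R$. If $m>m_c$, then $a(t)>0$ for all large $t$. If $m<m_c$, then $a(t)=0$ and $f(t)$ is uniformly bounded for all large $t$.
\end{theorem}

\begin{proof}
\noindent{\bf Case 1: $m\ge m_c$.} Put $D=f-F_0$ and $\beta=1+f+F_0$. By \eqref{eq:profile}, there is $r_1=r_1(R)\in(0,1)$ such that $\beta r^2\ge\frac72$ for $r\le r_1$ whenever $\la(t)=0$. Choose a smooth positive nonincreasing function $\chi(r)$, constant near $0$ and near $\infty$, with $r\chi'=-4\chi$ on $[r_1,2]$. Let $\psi=\int_0^rs\chi(s)\,ds$. Then $cr^2\le\psi\le Cr^2$ and
\[
\Delta\psi-\beta v\cdot\na\psi=(3-\beta r^2)\chi+r\chi'.
\]
Since $\beta\ge1$, this is always at most $C-c(1+r^2)$. If $\la(t)=0$, it is at most $-c(1+r^2)$, as one checks separately for $r\le r_1$, $r_1\le r\le2$ and $r\ge2$. If $\la(t)>0$, then $a(t)=0$ and $\int D\,dv=m-m_c\ge0$, so $\int D_-\,dv\le\int D_+\,dv$. In both situations, Lemma \ref{lem:kato} shows that $Y=\int D_-\psi\,dv$ satisfies
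\[
Y'\le C\int D_+\,dv-c\int(1+r^2)D_-\,dv.
\]
Adding a large multiple $K=K(R)$ of \eqref{eq:X}, we obtain
\[
(KX+Y)'\le-c\int(1+r^2)|D|\,dv.
\]
The last integral dominates $c(KX+Y)$. So $KX+Y$ decays exponentially, and therefore
\[
\int_t^{t+1}\|D(s)\|_{L^1}\,ds\le Ce^{-ct}.
\]
Conservation of mass gives $\|\nu_t-\nu_\infty\|\le2\|D(t)\|_{L^1}$, and the left side is nonincreasing by Proposition \ref{prop:unique}. This proves the estimate. In particular, $a(t)\to m-m_c$.\smallskip

\noindent{\bf Case 2: $m<m_c$.} Since $h_N\le h$, we have $\Phi_N(s)\ge\Phi(s)\ge-C\sqrt s$. So $H_N(f_N)\ge-C$ by Lemma \ref{lem:ft}. Proposition \ref{prop:std} and Fatou's lemma then show that $\na f+vh(f)\in L^2((0,\infty)\times\mathcal A)$ for every compact set $\mathcal A\subset\R^3\setminus\{0\}$.

Let $t_j\to\infty$. A subsequence of $f(t_j+\cdot)$ converges smoothly, away from the origin, to a solution $g\ge0$ with $\na g+vh(g)=0$. Hence $g=0$ or $g=F_{\mu'}$ for some $\mu'\ge0$. As $\int g\,dv\le m<m_c$, the case $\mu'=0$ is excluded, and $g$ is bounded. By \eqref{eq:profile}, $\la(t_j)$ cannot tend to zero. Therefore $\liminf_{t\to\infty}\la(t)>0$. For large times, $a=0$ and $f$ is smooth and uniformly bounded.

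For these times, $D=f-F_\mu$ has zero mass and solves $\pa_tD=\Delta D+\dv(v\beta D)$, where $\beta\ge1$ is bounded. We use Harris' theorem in the following form \cite{HM}. Let a Markov kernel $P$ satisfy $PV\le\gamma V+K$, with $V\ge0$ and $0<\gamma<1$. Assume that on $\{V\le L\}$, for some $L>2K/(1-\gamma)$, it dominates $\ep>0$ times a fixed probability measure. Then $P$ contracts measures $\sigma$ of zero mass in a norm $\int(1+\eta V)\,d|\sigma|$. Both $\eta>0$ and the contraction factor, which is less than one, depend only on $\gamma,K,L,\ep$.

We apply this to the kernels of the equation for $D$ over unit time intervals, with $V=r^2$. The first hypothesis follows from $\Delta V-\beta v\cdot\na V\le6-2V$, and the second from the Harnack inequality. The constants do not depend on the interval, so $\|D(t)\|_{L^1}$ decays exponentially.
\end{proof}

\begin{remark}
The exceptional set $\cB\setminus\cG$ in Theorem \ref{thm:generic} is not empty. To see this, fix $m\in(0,m_c)$, $\rho=m/(32\pi)$ and $\ep=\rho/10$. Let $f_0\in\cK$ have mass $m$ and support in $B_\ep$.

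First, $f_0\in\cB$. Otherwise $\int r^2f\,dv\le m(\ep^2+6t)\le m\rho^2/4$ for $t\le4\ep^2$, so the mass in $B_\rho$ is at least $3m/4$. Since $\int_{B_\rho}F_0\,dv\le8\pi\rho=m/4$, we get $\int(f-F_0)_+\,dv\ge m/2$ for these times. Then \eqref{eq:X} gives $2m\ep^2\le X(0)\le m\ep^2$, which is false.

Let $\kappa_*=\inf\{\kappa:\kappa f_0\in\cB\}\le1$. Comparison with $F_1$ shows that $\kappa_*>0$. Suppose $\kappa_*f_0\notin\cB$. By Theorem \ref{thm:relax}, its solution has $\inf_t\la(t)>0$. Then Proposition \ref{prop:unique} and \eqref{eq:gap} exclude blow-up for all $\kappa$ near $\kappa_*$, contrary to the definition of $\kappa_*$. So $\kappa_*f_0\in\cB$. It does not belong to $\cG$, because $\cG$ is open.
\end{remark}

\end{document}
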